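\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\ta}{\theta}
\newcommand{\Da}{\Delta}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Multipliers which force positive area]
{Cremer multipliers which force Julia sets of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known Julia sets of positive area belong to specially chosen maps. We show
that positive area can be forced by the multiplier of a single cycle. There is a
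dense uncountable set of angles $\ta$ such that every polynomial, of any degree
greater than one, having a cycle of multiplier $e^{2\pi i\ta}$ has a Julia set of
positive area. Nothing is assumed about the critical points.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The first polynomial Julia sets of positive area were found by Buff and
Ch\'eritat \cite{bc}. Among their examples are quadratic polynomials with a
\emph{Cremer point}, that is, an irrationally indifferent periodic point which is
not linearizable. These examples are limits of successive perturbations of a
polynomial with a Siegel disk of bounded type, and three facts make the
construction work. Each perturbation retains about one half of the Siegel disk.
Points near the boundary of the disk are very likely to fall into it
\cite{mcm}. Finally, by the theory of Inou and Shishikura \cite{is}, the perturbed
critical orbit stays near the old disk. Blokh, Buff, Ch\'eritat and Oversteegen
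\cite{bbco} used the last fact to study the topology of these Julia sets. They
showed that some of them are \emph{solar}, so that almost every external ray has
a degenerate impression.

Let us recall what has been learned since. Infinitely renormalizable quadratic
Julia sets of positive area, with a priori bounds, were constructed by Avila and
Lyubich \cite{al} and by Dudko and Lyubich \cite{dl2}. Arithmetic conditions for
positive area were studied by Qiao and Qu \cite{qq}. Cheraghi \cite{che} described
the critical limit sets of quadratic polynomials whose rotation numbers are of
high type, and Dudko and Lyubich \cite{dl} obtained a priori bounds for all
indifferent quadratic polynomials. Examples of positive area in higher degree can
be produced by embedding a quadratic example as a polynomial-like restriction.
To our knowledge, nothing was known about the area of the Julia set of an
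\emph{arbitrary} polynomial with a prescribed indifferent cycle.

The local dynamics, on the other hand, is now known to be governed by the
multiplier alone. Denote by $p_n/q_n$ the convergents of an irrational number
$\ta$, and call $\ta$ a \emph{Brjuno number} if $\sum q_n^{-1}\log q_{n+1}<\infty$.
The following theorem is due to Yoccoz in degree two. It was recently proved in
all degrees by Dudko, Luo and Zhang \cite{dlz}, using a reduction by Buff,
Ch\'eritat and Roesch \cite{bcr}.

\begin{theorem}[\cite{bcr,dlz}]\label{brjuno}
Let $f$ be a polynomial of degree at least two with a fixed point of multiplier
$e^{2\pi i\ta}$, where $\ta$ is irrational. This point is linearizable if and only
if $\ta$ is a Brjuno number.
\end{theorem}

Our aim is to show that the multiplier can also decide that the Julia set has
positive area.

\begin{theorem}\label{main}
There is a set $\Theta$ of non-Brjuno irrational numbers, uncountable in every
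interval, with the following property. If $\ta\in\Theta$ and a polynomial $f$ of
degree at least two has a cycle of multiplier $e^{2\pi i\ta}$, then the Julia set
of $f$ has positive area.
\end{theorem}

The set $\Theta$ does not depend on the degree or on the period. Thus in every
degree there are entire algebraic hypersurfaces of polynomials whose Julia sets
have positive area. Also, if the multiplier of a cycle is non-constant in a
holomorphic family of polynomials, then the parameters at which this very cycle is
Cremer and the area is positive are dense among those at which it is indifferent.

Theorem~\ref{main} does not reduce to the quadratic case, since the cycle need not
belong to a quadratic-like restriction. Several critical points may interact with
it at all scales, and other critical orbits may be dense in the Julia set. We keep
the scheme of \cite{bc}, but each of its three ingredients needs a new proof.
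\begin{enumerate}
\item Siegel disks stay close to the unperturbed one (Theorem~\ref{cont}). This
is deduced from the bounds of \cite{dlz} by a maximum principle in the parameter
space. The idea of reducing to polynomials with all critical points on the
boundary of the disk is that of \cite{bcr}.
\item A definite part of the Siegel disk is retained (Lemma~\ref{fat}). In place
of parabolic explosion we use an approximate form of Fatou's count of petals and
the Schwarzian derivative argument of Graczyk and \'Swi\c{a}tek \cite{gs}.
\item Few points escape (Lemma~\ref{toll}). This is the ``toll belts'' argument of
\cite{bc}, carried out with no control of the critical orbits which start away
from the disk.
\end{enumerate}

The numbers in $\Theta$ are constructed by induction and are not explicit. We do
not know whether every Cremer Julia set has positive area, or whether
Theorem~\ref{main} holds for rational maps.

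\section{Preliminaries}

\subsection{General facts and notation}

We write $D(z,s)$ for a Euclidean disk and $\D_s=D(0,s)$. Hyperbolic metrics have
curvature $-1$. Compact sets converge in the Hausdorff metric $d_H$. The distance
from $t\in\R$ to the nearest integer is $\langle t\rangle$. An irrational number is
\emph{noble} if all but finitely many of its partial quotients are equal to $1$.

For $0<|\mu|\le1$ and $a=(a_2,\dots,a_d)\in\C^{d-1}$ put
\[
f_{\mu,a}(z)=\mu z+a_2z^2+\dots+a_dz^d .
\]
If $\mu$ is not a root of unity, then $f=f_{\mu,a}$ has a unique formal
\emph{linearizer} $\phi(w)=w+\dots$ with $f(\phi(w))=\phi(\mu w)$. Its coefficients
are polynomials in $a$. Denote its radius of convergence by $r(f)$. The map $\phi$
is univalent on $\D_{r(f)}$, and $f$ is injective on its image. If $|\mu|=1$,
$a\ne0$ and $r(f)>0$, this image is the (open) Siegel disk $\Da(f)$.

\begin{lemma}\label{kam}
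Let $\al$ be of bounded type and $\la=e^{2\pi i\al}$. There is $c\in(0,1)$ such that
the following holds for all small $\e$. Suppose that
$\mu,\tilde\mu\in[\frac12,1]\la$, that $r(f_{\mu,a})\ge1$, and that
$|\mu-\tilde\mu|+|a-\tilde a|\le\e$. Then $r(f_{\tilde\mu,\tilde a})\ge1-\e^c$, and
the two linearizers satisfy $|\phi^{-1}\circ\tilde\phi(w)-w|\le\e^c$ for
$|w|<1-\e^c$.
\end{lemma}

\begin{proof}
By Koebe's estimates, the map $\phi^{-1}\circ f_{\tilde\mu,\tilde a}\circ\phi$ is
defined for $|w|\le1-\e^{1/(10d)}$ and differs from $\tilde\mu w$ by at most
$\sqrt\e$. We have $|\tilde\mu^k-1|\ge\mathrm{const}/k$ for $k\geq1$. Newton's
method in the proof of Siegel's theorem (see \cite[II.6]{cg}) loses a width
$\delta$ of the domain as soon as the initial error is smaller than a fixed power
of $\delta$. This gives the lemma.
\end{proof}

\begin{theorem}[Shishikura, Zhang \cite{zha}]\label{zhang}
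If $\al$ is of bounded type, then every Siegel disk of rotation number $\al$ of a
polynomial of degree $d\ge 2$ is a $K(\al,d)$-quasidisk with a critical point on
its boundary.
\end{theorem}

Fix such an $\al$ and let $a$ vary in a compact subset of $\{a_d\ne0\}$. The Siegel
disks are uniformly bounded and contain a fixed neighborhood of $0$. Hence their
Riemann maps are equicontinuous on $\ol\D$. A limit of these maps is a linearizing
map with a critical point on the boundary of its image. Therefore the normalized
Riemann map and the closed Siegel disk depend continuously on $a$.

\subsection{Siegel polynomials}\label{siegel}

In this subsection $f$ is a fixed polynomial with a Siegel disk $\Da=\Da(f)$ of
bounded type, and constants depend on $f$. Let $X=\widehat\C\setminus\ol\Da$, let
$\varrho_X$ be its hyperbolic metric, and let $B(x,r)$ denote hyperbolic balls in
$X$. The norm $\|Df\|$ refers to $\varrho_X$. We set $\|Df(z)\|=\infty$ if
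$f(z)\in\ol\Da$ and $z\in X$.

Extend the linearizing map $\ol\Da\to\ol\D$ to a quasiconformal homeomorphism
$\Psi$ of $\C$. We measure the height of a point in two ways:
\[
h(z)=\dist(z,\ol\Da),\qquad H(z)=\max(|\Psi(z)|-1,\,0).
\]
Near $\ol\Da$ each of $h,H$ is bounded by a positive power of the other, and
$\varrho_X\asymp1/h$. Moreover, $\log H$ is Lipschitz with respect to $\varrho_X$
up to an additive constant. Say that $z\in X$ is \emph{$s$-captured} if
$f(z)\in\Da$ and $\dist(f(z),\partial\Da)\ge s$.

The next lemma is a version of estimates from \cite{mcm} (see also \cite{wyzz}).
We prove it because we assume nothing about the critical points outside $\ol\Da$.

\begin{lemma}\label{block}
There are $C,\kappa>1$, $h_0>0$, and a constant $c_r>0$ for each $r>0$, with the
following property. For every $x$ with $0<h(x)\le h_0$ there is
$m=m(x)\le C/H(x)$ such that, with $x'=f^m(x)$:
\begin{enumerate}
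\item $H(x)/C\le H(f^j(x))\le CH(x)$ for $j\le m$, and $H(f(x'))\le CH(x)$;
\item $B(x',C)$ contains a closed Euclidean disk of radius $h(x')/C$ which
consists of $H(x)^\kappa$-captured points;
\item either $H(f(x'))\ge c_rH(x)$, or $B(x',r)$ contains a
$c_rH(x)^\kappa$-captured point;
\item $\|Df^j(x)\|\ge1/2$ for $j\le m$, and $\|Df^{m+1}(x)\|\ge1+1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm of the Riemann map of $X$ gives an external coordinate $s+iy$,
$y>0$. In it $f|\partial\Da$ becomes a homeomorphism $g$ of $\R$. Since $\Da$ is a
quasidisk, $g$ is quasisymmetrically conjugate to a translation, and its iterates
are uniformly quasisymmetric. Also, $H(s+iy)$ is comparable to the length of the
arc $\Psi([s-y,s+y])$.

All critical points close to $\ol\Da$ lie on $\partial\Da$. Hence there is $\e_0>0$
such that, if $z$ is close to $\ol\Da$ and $f(z)=s+iy\in X$, the inverse branch
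$f(z)\mapsto z$ extends to the half-disk of radius $\e_0$ centered at $s$. It takes
values in $X'=X\setminus f^{-1}(\ol\Da)$. By the Schwarz lemma,
\begin{equation}\label{onestep}
\|Df(z)\|\ge(1-O(y^2))\,\varrho_{X'}(z)/\varrho_X(z).
\end{equation}

Let $x=s+iy$ and $I_0=[s-Ky,s+Ky]$, where $K$ is chosen below. Put $I_j=g^j(I_0)$,
and let $m$ be the first index such that $I_m$ contains a critical point. As the
rotation number is of bounded type, $m=O(1/H(x))$ and the projections of
$I_0,\dots,I_m$ to the circle overlap boundedly. So $\sum_{j\le m}|I_j|\le L$, with
$L$ independent of $K$.

Let $\C_j$ be the plane slit along the complement in $\R$ of the interior of $I_j$.
By reflection, the branch of $g^{-1}$ taking $I_{j+1}$ to $I_j$ extends to a
univalent map from the intersection of $\C_{j+1}$ with a disk of radius $\e_0$ into
$\C_j$. On the hyperbolic $1$-neighborhood of $I_{j+1}$ in $\C_{j+1}$ it expands
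hyperbolic lengths by a factor of at most $1+O(|I_{j+1}|)$. (This is the usual
approximate Schwarz lemma, compare \cite{dfdm}.) The product of these factors is
bounded in terms of $L$. Thus all the branches $I_m\to I_j$ are univalent on a disk
$D=D(g^m(s),c|I_m|)$, with $c$ independent of $K$.

By quasisymmetry and Koebe's theorem, their derivatives on the concentric disk of
half the radius are comparable to $|I_j|/|I_m|$. If $K$ is large, the image of this
smaller disk under the branch $I_m\to I_0$ contains $x$. Fix such a $K$. Then for
$j\le m$ the point $f^j(x)$ has external height comparable to $|I_j|$ and lies
within $O(|I_j|)$ of $I_j$. This proves the first part of (1). It also gives a
critical point $\omega\in\partial\Da$ with $|x'-\omega|\asymp h(x')$.

Choose $b\in\partial\Da$ with $|b-\omega|=|x'-\omega|$. Then
$|f(x')-f(\omega)|\asymp|f(b)-f(\omega)|$, and by quasisymmetry
\begin{equation}\label{last}
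|\Psi(f(x'))-\Psi(f(\omega))|\asymp|\Psi(f(b))-\Psi(f(\omega))|
=|\Psi(b)-\Psi(\omega)|\asymp H(x).
\end{equation}
This completes (1).

The set $f(B(x',r))$ contains a disk centered at $f(x')$ of radius
$2c'_r|f(x')-f(\omega)|$, for some $c'_r>0$. If $h(f(x'))\ge c'_r|f(x')-f(\omega)|$,
then \eqref{last} gives the first alternative in (3). Otherwise this disk contains
a disk of comparable size lying in the quasidisk $\Da$, which gives the second
alternative.

Let $\tau$ be a non-trivial local deck transformation of $f$ at $\omega$. The
quasidisk $\Da$ contains a disk of radius comparable to $h(x')$ within distance
$h(x')$ of $\omega$. Its image under $\tau$ misses $\ol\Da$, because $f$ is
injective on $\ol\Da$. The central part of this image lies at bounded hyperbolic
distance from $x'$, since $X$ is a quasidisk. This proves (2).

By (2), the ratio $\varrho_{X'}(x')/\varrho_X(x')$ exceeds $1$ by a definite amount.
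Since $\sum|I_j|^2\le L\max|I_j|$ tends to $0$ with $h(x)$, inequality
\eqref{onestep} gives (4).
\end{proof}

Call $x,\dots,f^{m+1}(x)$ the \emph{block} of $x$. An orbit segment
$x,\dots,f^t(x)$ contained in $\{0<h\le h_0\}$ splits into $n$ consecutive blocks
and an incomplete one. By (4),
\begin{equation}\label{expand}
\|Df^t(x)\|\ge\tfrac12(1+1/C)^n .
\end{equation}

We shall use the following \emph{lifting remark}, for $f$ and for other
polynomials. Let $P$ be a compact forward invariant set which contains all the
critical points lying in a closed set $N$. Suppose that $\|Df^t\|\ge1/\Lambda$, in
the hyperbolic metric of $\widehat\C\setminus P$, along all orbit segments in
$N\setminus P$. Consider such a segment whose points are at distance more than
$\Lambda R$ from $\partial N$. Then every path of length at most $R$ issuing from
its last point lifts along the segment, and the lifts have length at most
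$\Lambda R$. Indeed, the length estimate holds as long as all the lifts stay in $N$,
and it prevents them from reaching $\partial N$. In particular they meet no
critical point.

\begin{lemma}\label{attr}
Suppose that $f=f_{\la,a}$ has $r(f)=1$ (we allow $a_d=0$), and fix $B\ge1$. Let
$\tilde f=f_{\mu,\tilde a}$, where $\mu=(1-\e^B)\la$, $|\tilde a-a|\le\e$ and
$r(\tilde f)\ge1$. Let $\tilde\phi$ be its linearizer and $Z=\tilde\phi(\D)$. Then
$\sup_Zh\to0$ as $\e\to0$, uniformly in $\tilde a$.
\end{lemma}

\begin{proof}
By Lemma~\ref{kam} and the H\"older continuity of $\phi$, there is $c_1>0$ with the
following property. Every point of $\Da$ at distance at least $\e^{c_1}$ from
$\partial\Da$ has an $\tilde f$-preimage in $Z\cap\Da$. As $\tilde f$ is injective
on $Z$, no point of $Z\cap X$ is mapped to such a point.

Fix a small $\sigma>0$, depending only on $f$ and $d$. We claim that
$H<\e^\sigma$ on $\tilde\phi(\D_{1-\e^{4B}})$ for small $\e$. Suppose not. Then the
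image of some radius contains an arc on which $H$ runs from $\e^{2\sigma}$ to
$\e^\sigma$. Its hyperbolic length is $O(B\log(1/\e))$ in $Z$, and at least
$\mathrm{const}\cdot\sigma\log(1/\e)$ in $X$. So it contains a point $x$ with
$\varrho_Z(x)=O(B/\sigma)\varrho_X(x)$. By Koebe's theorem $B(x,r)\subset Z$, for
some $r>0$ independent of $\e$. Put $H_0=H(x)\in[\e^{2\sigma},\e^\sigma]$.

Follow the $f$-orbit of $x$ block by block, and apply Lemma~\ref{block}(3) with
radius $r/4$. If the second alternative occurs, stop and pull back the captured
point. By the lifting remark its pullback lies in $B(x,r/2)$. If the first
alternative occurs $n$ times in a row, stop as well and pull back a captured point
given by Lemma~\ref{block}(2). By \eqref{expand} and Koebe's theorem its pullback
lies in $B(x,r/2)$, provided that $n=n(r)$ is large. In both cases we obtain an
$f$-orbit $z_0,\dots,z_t$ such that
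\[
z_0\in B(x,r/2),\qquad t=O(1/H_0),\qquad H(z_j)\asymp H_0,
\]
and $z_t$ is $c'H_0^\kappa$-captured. The constants here depend on $r$, but the
exponent $\kappa$ does not.

Now pull $z_t$ back by $\tilde f$ along this orbit. At each step the
$\tilde f$-preimage differs from the $f$-preimage by $O(\e^{1/d})$. In the metric
$\varrho_X$ this is at most $\e^{1/d}H_0^{-\kappa'}$, with $\kappa'$ depending only
on $f$. The inverse branches of the iterates of $f$ along the orbit are
$2$-Lipschitz on the balls $B(z_j,1)$. So the total error is
$O(\e^{1/d}H_0^{-\kappa'-1})$, which tends to $0$ if $\sigma$ is small. Therefore
$z_t$ lies on the $\tilde f$-orbit of a point of $B(x,r)$, and $z_t\in Z\cap X$. But
$\tilde f(z_t)$ lies in $\Da$, at distance at least $c'H_0^\kappa-O(\e)>\e^{c_1}$
from $\partial\Da$ if $\sigma$ is small. This contradiction proves the claim.

Finally, let $J$ be a radial segment from the circle $|w|=1-\e^{4B}$ to the unit
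circle. By Koebe's estimate, $\tilde f(\tilde\phi(J))=\tilde\phi(\mu J)$ has diameter
$O(\e^B)$. Since $\tilde\phi(J)$ is connected and starts near $\ol\Da$, its diameter
also tends to $0$.
\end{proof}

\subsection{Zakeri polynomials}

Fix $d\ge3$. A polynomial of degree $d$ with a Siegel disk of bounded type at $0$
is a \emph{Zakeri polynomial} if all its critical points lie on the boundary of
this disk. The monic ones have connected Julia sets, so they form a bounded
family.

A \emph{mother hedgehog} at an irrationally indifferent fixed point is a full
continuum which contains this point, is mapped homeomorphically onto itself, and
has a critical point on its boundary. For example, a closed Siegel disk of bounded
type is one. We use \cite[Theorem A]{dlz} in the following form.

\begin{theorem}[Dudko--Luo--Zhang]\label{dlz}
Let $f_n$ be monic Zakeri polynomials of degree $d$ with noble rotation numbers.
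Suppose that they converge to a polynomial $f$ with an irrational rotation number
at $0$. Then $f$ has a unique mother hedgehog at $0$, and it contains every
Hausdorff limit of the sets $\ol{\Da(f_n)}$.
\end{theorem}

To pass to arbitrary polynomials, put
$\mathcal S_\mu=\{a\in\C^{d-1}: r(f_{\mu,a})\ge1\}$. This set is compact, by the
compactness of the class of normalized univalent functions. It contains
polynomials of all degrees up to $d$.

\begin{lemma}\label{shilov}
Let $\la=e^{2\pi i\al}$ with $\al$ of bounded type, and let $u$ be pluriharmonic in
a neighborhood of $\mathcal S_\la$. Then $\max_{\mathcal S_\la}u$ is the supremum
of $u$ over those $a$ for which $f_{\la,a}$ is a Zakeri polynomial of degree $d$
with $r(f_{\la,a})=1$.
\end{lemma}

\begin{proof}
Let $\delta>0$, and let $a^0$ maximize $u+\delta|a|^2$ on $\mathcal S_\la$. It is
enough to show that $f=f_{\la,a^0}$ is such a polynomial. The point $a^0$ is not
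interior, so $r(f)=1$ by Lemma~\ref{kam}. Suppose that $\partial\Da(f)$ contains at
most $d-2$ critical points, counted with multiplicity.

Take a small $\e$ and put $\mu=(1-\e^{3/c})\la$, with $c$ from Lemma~\ref{kam}. A
linear conjugacy rescales $r$. Hence by that lemma every point of
$\mathcal S_\la$ is within $O(\e^3)$ of $\mathcal S_\mu$, and conversely.

We claim that through every $a\in\mathcal S_\mu$ with $|a-a^0|<\e$ there passes an
analytic set of positive dimension contained in $\mathcal S_\mu$. The linearizer
$\phi_a$ of $f_{\mu,a}$ solves the equation $f_{\mu,a}(z)=\phi_a(\mu w)$, so it is
continuous and injective on $\ol\D$. Let $\omega_i=\phi_a(w_i)$, $|w_i|=1$, be the
critical points in $\phi_a(\ol\D)$, and let $m_i$ be their multiplicities. By
Lemma~\ref{attr} they are close to $\ol{\Da(f)}$, and so $\sum m_i\le d-2$.

For $a'$ near $a$, the map $\phi_{a'}$ is defined near $\ol\D_{|\mu|}$ and depends
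holomorphically on $a'$. Require that all the $m_i$ critical points of $f_{\mu,a'}$
near $\omega_i$ be mapped to $\phi_{a'}(\mu w_i)$. In terms of symmetric functions
these are $\sum m_i$ holomorphic equations. They hold at $a$, so they define an
analytic set of positive dimension. For $a'$ in this set, the solution
$z=\phi_{a'}(w)$ of $f_{\mu,a'}(z)=\phi_{a'}(\mu w)$ continues to all of $\D$. Away
from the points $w_i$ this follows from the implicit function theorem. Near $w_i$
it holds because $\phi_{a'}(\mu w)$ omits, for $w\in\D$, the only critical value of
the local branched covering at $\omega_i$. The claim is proved.

Write $u+\delta|a|^2=v+\delta|a-a^0|^2$, where $v$ is pluriharmonic. By the claim,
the maximum of $v$ on $\mathcal S_\mu\cap\{|a-a^0|\le\e\}$ is attained at a point
with $|a-a^0|=\e$. (Add a small strictly plurisubharmonic term to $v$ and let it
tend to $0$.) This maximum is at least $v(a^0)-O(\e^3)$. At a nearby point of
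$\mathcal S_\la$, the function $u+\delta|a|^2$ is then at least
$v(a^0)+\delta\e^2-O(\e^3)$. This contradicts the choice of $a^0$.
\end{proof}

\begin{theorem}\label{cont}
Let $f_n\to f$ be polynomials of the same degree which fix $0$. Suppose that their
rotation numbers $\al_n$ and $\al$ at $0$ are noble. Then
$\ol{\Da(f_n)}\to\ol{\Da(f)}$.
\end{theorem}

\begin{proof}
Take $d\ge3$ not smaller than the degree. For a noble $\al'$ and $j\ge1$, let
$E_j(\al')$ be the supremum of $|g^j(z)/z-1|$ over all Zakeri polynomials $g$ of
degree $d$ and rotation number $\al'$, and all $z\in\Da(g)$. This quantity is
invariant under linear conjugacy. For fixed $w\in\D\setminus\{0\}$ the function
\[
u(a)=\log\bigl|\phi_a(e^{2\pi ij\al'}w)/\phi_a(w)-1\bigr|
\]
satisfies the assumptions of Lemma~\ref{shilov}. Consequently
$|f_n^j(z)/z-1|\le E_j(\al_n)$ on $\Da(f_n)$.

By Theorem~\ref{dlz}, $\limsup_nE_j(\al_n)$ is at most the supremum of
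$|g^j(z)/z-1|$ over the Siegel disks of a compact family of monic polynomials $g$
of rotation number $\al$. By the equicontinuity noted after Theorem~\ref{zhang},
this is at most $E(\langle j\al\rangle)$, where $E(t)\to0$ as $t\to0$.

Let $Y$ be a Hausdorff limit of the sets $\ol{\Da(f_n)}$, and let $\Da=\Da(f)$. The
continuum $Y$ is forward invariant under $f$, and it contains $0$ and a critical
point. So it meets every invariant curve in $\Da$, and $Y\supset\ol\Da$. Moreover,
$|f^j(y)-y|\le E(\langle j\al\rangle)|y|$ for $y\in Y$. Therefore the map
$j\al\mapsto f^j(y)$ extends to a loop $\gamma_y:\R/\mathbb Z\to Y$, and this loop
depends continuously on $y$.

Suppose that $Y\ne\ol\Da$. Then there are points $y\in Y\setminus\ol\Da$ arbitrarily
close to $\partial\Da$. For these, $\gamma_y$ winds around $0$. It misses $\ol\Da$,
since every orbit in $\gamma_y$ is dense in it. So $\ol\Da$ is surrounded by a loop
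in the filled Julia set. This is impossible, because $\partial\Da$ lies in the
Julia set.
\end{proof}

\section{Main theorem}

Until the final construction, $f$ is a polynomial of degree $d$ with a Siegel disk
$\Da$ at $0$ of noble rotation number $\al=[b_0;b_1,b_2,\dots]$. We keep the
notation of Subsection~\ref{siegel}. With $p_n/q_n$ the convergents of $\al$, put
\begin{equation}\label{pert}
\al^{(n)}=[b_0;b_1,\dots,b_n,\lceil e^{q_n}\rceil,1,1,1,\dots].
\end{equation}
Say that measurable sets $G_n$ have \emph{lower density at least $\delta$ in $\Da$}
if $\liminf\area(G_n\cap O)\ge\delta\area(O)$ for every open $O\subset\Da$.

\begin{lemma}\label{fat}
Let $f_n\to f$ be polynomials of degree $d$ which fix $0$ with rotation numbers
$\al^{(n)}$ (possibly along a subsequence). Then the Siegel disks $Z_n=\Da(f_n)$
have lower density at least $\delta(d)>0$ in $\Da$.
\end{lemma}

\begin{proof}
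We may pass to subsequences freely. Write $q=q_n$, $\zeta=e^{2\pi ip_n/q_n}$,
$F=f_n^q$ and $\e=\langle q\al^{(n)}\rangle=e^{-q(1+o(1))}$.

Changing the linear coefficient of $f_n$ by $O(q^{-2})$ gives a polynomial of
rotation number $\al$. Let $w\in\D$ be the linearizing coordinate of its Siegel
disk. These coordinates converge to the one of $\Da$. On compact subsets of $\D$ we
have $f_n(w)=e^{2\pi i\al}w+O(q^{-2})$. Hence, as in \cite{jel},
$f_n^j(w)=\zeta^jw+O(1/q)$ for $j\le q$. Put
\[
\xi(w)=F(w)-w,\qquad \psi(w)=\frac1q\sum_{j=0}^{q-1}\zeta^{-j}f_n^j(w).
\]
Then $\xi\to0$ and $\psi\to\mathrm{id}$ locally uniformly, and
\begin{equation}\label{avg}
\psi\circ f_n=\zeta\psi+\zeta\xi/q .
\end{equation}

\smallskip\noindent\emph{Step 1: the size of $\xi$.}
The functions $u_n=q^{-1}\log|\xi(w)/w|$ are subharmonic, with $\limsup u_n\le0$
and $u_n(0)\to-1$. So we may assume that they converge in $L^1_{\rm loc}$ to a
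subharmonic function $u\le0$, and $\xi$ has $O(q)$ zeros in each compact set.

By \eqref{avg}, the non-zero roots of $\xi$ form cycles of exactly $q$ points, each
lying on a curve $|\psi|=\mathrm{const}$. Thus we may assume that they accumulate
only on a locally finite family of circles centered at $0$, and possibly at $0$.
In the complementary annuli $u_n$ is harmonic and converges locally uniformly.

Since $F$ commutes with $f_n$, we have $|\xi\circ f_n|\asymp|\xi|$. Hence $u$ is
invariant under the rotation by $\al$, and it is radial. In each of the annuli
$u=\nu\log|w|+\mathrm{const}$ for some $\nu\ge0$, and there
\begin{equation}\label{slope}
w\,\xi'(w)/\xi(w)=\nu q+o(q)
\end{equation}
locally uniformly.

Each cycle contributes a unit mass to the Riesz measure of $u_n$. If $u$ vanished
identically, the cycles would leave every compact set, and $u_n\to0$ locally
uniformly. This contradicts $u_n(0)\to-1$. So $u<0$, and by Hartogs' lemma $\xi$ is
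exponentially small in $q$ on compact sets.

\smallskip\noindent\emph{Step 2: $\nu\le d-1$ in each annulus.}
Assume that $\nu>0$, and put $t(w)=-w/(\nu q\,\xi(w))$. By \eqref{slope},
\[
t(F(w))=t(w)+1+o(1).
\]
Let $T=e^{-qu(w_0)}$, where $w_0$ is a fixed point of the annulus, so that
$T\to\infty$. By \eqref{slope}, the map $t$ is a covering of degree $k=\nu q+o(q)$
from a subannulus onto $\{T/100<|t|<100T\}$. Let $B_1,\dots,B_k$ be the components
of $\{|t-T|<T/4\}$, and let $N=\lfloor T\rfloor$. An $F$-orbit starting in $B_i$
stays for the next $N$ steps in the component of
$\{|\arg t|<\pi/4,\ T/2<|t|<10T\}$ which contains $B_i$. Thus an orbit of length $N$
visits at most one of the sets $B_i$.

We claim that, for large $n$, every $B_i$ contains a point $F^j(v)$, where $j<N$
and $v$ is a critical value of $F$. Since $F$ has at most $(d-1)q$ finite critical
values, this gives $\nu\le d-1$.

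If the claim fails for $B_i$, then all inverse branches of $F^N$ are univalent on
$B_i$. Near $B_i$ use the coordinate $s=\log(t/T)$. By \eqref{slope} it is
asymptotically an affine function of the original coordinate $z$. Take the branch
which follows the backward orbit, within the annulus, of the point $t=T(1+i/8)$.
Near this point the branch converges to $s\mapsto\log(e^s-1)$. By Koebe's theorem
the branches, viewed in the affine coordinate, form a normal family on the domain
$|e^s-1|<1/4$. But their limit cannot be holomorphic at $s=0$. This proves the
claim.

\smallskip\noindent\emph{Step 3: a certain invariant curve leaves every compact
subset of $\Da$.}
Let $\phi_n:\D\to Z_n$ be a Riemann map fixing $0$, and put
$\chi(W)=\phi_n(e^{2\pi i\e W})$ for $\Im W>0$. This map has period $1/\e$, and it
is univalent on vertical half-strips of that width. Also,
$F\circ\chi(W)=\chi(W\pm1)$. By Koebe's theorem, with absolute constants,
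\begin{equation}\label{speed}
|\chi'(W)|\asymp|F(z)-z|\qquad\text{for } z=\chi(W),\ \Im W\ge1 .
\end{equation}
Let $D\subset\Da$ be a closed invariant subdisk. We show that, for large $n$, the
curve $\chi(\R+i)$ is not contained in $D$.

Suppose that it is. Then so is $\chi(\{\Im W\ge1\})$. On $D$ both $F-\mathrm{id}$
and its derivative tend to $0$. So by \eqref{speed}, $|\chi'(x+i)|\to0$ uniformly in
$x$. Moreover, $|\chi'(x+iy)|\asymp|\chi'(x+i)|$ for $1\le y\le Y_n$, where
$Y_n\to\infty$. The area of $Z_n$ is bounded, and hence
\[
A_n:=\int_0^{1/\e}|\chi'(x+i)|^2\,dx=O(1/Y_n)\to0 .
\]

Put $\mathcal N=\chi''/\chi'$, and let $S\chi=\mathcal N'-\mathcal N^2/2$ be the
Schwarzian derivative. Suppose that $0<y_0\le1$ and
\begin{equation}\label{nonlin}
|\mathcal N(x+iy)|\le 1/(10y)\qquad\text{for all $x$ and all } y_0<y\le1 .
\end{equation}
(This is vacuous if $y_0=1$.) For $y\in[y_0,1]$ we then have
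$|\chi'(x+iy)|\le y^{-1/10}|\chi'(x+i)|$. Thus $\chi(x+iy)$ lies in a fixed compact
set $D'\subset\Da$, on which $Sf_n$ is bounded, and
$y\int_0^{1/\e}|\chi'(x+iy)|^2dx\le A_n$.

Let $\be=(\sqrt5-1)/2$, and choose $k\ge0$ with $\be^{k+1}<y\le\be^k$. Let $Q$ be the
denominator of the $(n+k)$-th or of the $(n+k+1)$-th convergent of $\al^{(n)}$.
Then $f_n^Q\circ\chi(W)=\chi(W+\tau)$, where $|\tau|$ equals $\be^k$ or $\be^{k+1}$
respectively. The points $W_j=W+j\al^{(n)}/\e$, $0\le j<Q$, are $\be^k$-separated
modulo $1/\e$. The chain rule for the Schwarzian derivative gives, for $\Im W=y$,
\[
|S\chi(W+\tau)-S\chi(W)|
=\Bigl|\sum_{j<Q}Sf_n(\chi(W_j))\,\chi'(W_j)^2\Bigr|=O(A_n/y^2).
\]

By univalence, the functions $W\mapsto y^2S\chi(x+yW)$ form a normal family, and
their limits as $n\to\infty$ are bounded by $6/(\Im W)^2$. By the last estimate
each limit has two real periods of ratio $\be$. So it is constant, and hence zero.
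Thus $y^2|S\chi(x+iy)|=o(1)$, uniformly in $x$, $y_0$ and $y\in[y_0,1]$.

Taking $y=1$, we see that every affinely normalized limit of $\chi(x+\cdot)$ is a
M\"obius map. As $F'\to1$, it conjugates a translation to a translation, so it is
affine. Therefore $\mathcal N(x+i)=o(1)$. Integrating
$\mathcal N'=S\chi+\mathcal N^2/2$, we get
\[
|\mathcal N(x+iy)|\le o(1)+\int_y^1\Bigl(o(1)+\frac1{200}\Bigr)\frac{ds}{s^2}
\le\frac1{100y}\qquad\text{for } y\in[y_0,1].
\]
By continuity, \eqref{nonlin} holds for every $y_0>0$ when $n$ is large. Then
$Z_n\subset D'$. But $\partial Z_n$ contains a critical point of $f_n$, and $D'$
does not. This is a contradiction.

\smallskip\noindent\emph{Step 4: the density.}
Fix a compact subannulus $\mathcal A$ of one of the annuli of Step 1. By Step 3
there is a vertical half-line $\{x+iy:y\ge1\}$ whose image under $\chi$ runs from
$0$ across a neighborhood of $\mathcal A$. Let $w\in\mathcal A$ be a point of this
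image, corresponding to $W=x+iy$.

By \eqref{slope} and Step 2, $|\xi|$ varies by a bounded factor on the disk
$D(w,|w|/(dq))$. The curve leaves this disk before its parameter descends to $1$.
So \eqref{speed} gives $y\ge c|w|/(dq|\xi(w)|)$, with $c$ an absolute constant. If
$y\le1/\e$, then by Koebe's theorem $Z_n$ contains, in the coordinate $w$, a disk
centered at $w$ of radius comparable to $y|\xi(w)|$. If $y>1/\e$, then Koebe's
theorem for $\phi_n$ gives such a disk of a radius independent of $n$. In both
cases $Z_n$ contains a disk centered at $w$ of radius $c'|w|/(dq)$, with $c'$
absolute.

By \eqref{avg}, in the coordinate $\psi$ the maps $f_n^j$, $j\le q$, are the
rotations by $\zeta^j$, up to exponentially small errors. The set $Z_n$ is
invariant. Hence on every circle $|\psi|=\rho$ in $\mathcal A$ it contains $q$
equally spaced arcs of length at least $c'\rho/(2dq)$. The annuli cover $\D$ up to a
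set of zero area, and the lemma follows.
\end{proof}

In the next two lemmas the rotation numbers of $f_n$ play no role. We assume only
the following.

\smallskip
\noindent$(*)$ \emph{The polynomials $f_n$ have degree $d$ and converge to $f$. The
compact sets $P_n$ satisfy $f_n(P_n)\subset P_n$ and $P_n\to\ol\Da$. There is a
neighborhood of $\ol\Da$ in which every critical point of $f_n$ belongs to $P_n$.}
\smallskip

Let $\varrho_n$ be the hyperbolic metric on the components of
$\widehat\C\setminus P_n$. Then $\varrho_n\to\varrho_X$ locally uniformly in $X$,
and $\varrho_n(z_n)\to\infty$ whenever $h(z_n)\to0$. Norms of derivatives of $f_n$
refer to $\varrho_n$. Fix a closed neighborhood $N=\{h\le h_1\}$, with $h_1\le h_0$
so small that $N$ lies well inside the neighborhood from $(*)$.

\begin{lemma}\label{robust}
Assume $(*)$. For large $n$, we have $\|Df_n^t(x)\|\ge1/3$ whenever
$x,\dots,f_n^t(x)\in N\setminus P_n$.
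\end{lemma}

\begin{proof}
We begin with an observation. Let $\pi$ be a universal covering of a component of
$\widehat\C\setminus P_n$ with $\pi(0)=f_n^t(x)$, and let $s<1$. Suppose that
$\pi(\D_s)$ is so small that its pullbacks along the orbit stay close to $N$. The
critical points there lie in $P_n$. So $\pi|\D_s$ lifts under $f_n^t$ to a map into
$\widehat\C\setminus P_n$, and $\|Df_n^t(x)\|\ge s$ by the Schwarz lemma. By
Montel's and Hurwitz's theorems, this applies in two situations, with $t$ fixed:
when $n$ is fixed and $f_n^t(x)$ tends to $P_n$, and when $n\to\infty$ and
$h(f_n^t(x))\to0$. In both of them $\liminf\|Df_n^t(x)\|\ge1$.

Consider an $f$-orbit segment in $N\setminus\ol\Da$ which has an endpoint on
$\partial N$ and along which $\|Df^t\|<4$. By \eqref{expand} it contains a bounded
number of blocks, and $\|Df\|\le16$ at each step. By \eqref{onestep}, these steps
start at a definite hyperbolic distance from $f^{-1}(\ol\Da)$. So by parts (1) and
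(3) of Lemma~\ref{block}, $H$ is bounded below on the segment, and the blocks have
bounded length. Hence there is $m$ such that every segment of length $m$ in
$N\setminus\ol\Da$ with an endpoint on $\partial N$ has $\|Df^m\|\ge4$.

For large $n$, orbit segments of $f_n$ in $N\setminus P_n$ then satisfy:
\begin{enumerate}
\item[(a)] $\|Df_n^t\|\ge1/3$, if $t<2m$ and the segment meets $\partial N$;
\item[(b)] $\|Df_n^m\|\ge3$, if an endpoint of the segment is on $\partial N$.
\end{enumerate}
Indeed, a sequence of such segments subconverges to an $f$-orbit which starts in
$X$. If this orbit stays in $X$, the norms converge, and we use \eqref{expand} and
the choice of $m$. If it falls into $\ol\Da$, the norm at that step tends to
infinity. The norms at the later steps are then bounded below by the observation.

Fix such an $n$ and argue by induction on $t$. The function $v=\log\|Df_n^t\|$ is
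continuous on the set of admissible points $x$. Suppose that its infimum is
negative. By the observation, the infimum is attained at some $x$. The function $v$
satisfies $\nabla^2v=\varrho_n^2(e^{2v}-1)$, so it has no negative interior local
minimum. Therefore the orbit segment of $x$ meets $\partial N$. If $t<2m$, we use
(a). Otherwise the segment contains a subsegment as in (b). Applying the induction
hypothesis to the two remaining parts, we get
$\|Df_n^t(x)\|\ge\frac13\cdot3\cdot\frac13$.
\end{proof}

\begin{lemma}\label{toll}
Assume $(*)$. Let $T_n$ be integers, and let $G_n$ be sets of lower density at least
$\delta>0$ in $\Da$. Suppose that
\[
\sup\{h(f_n^j(z)): z\in G_n,\ 0\le j\le T_n\}\to0 .
\]
Let $E_n$ be the set of points of $\Da$ whose $f_n$-orbit leaves $N$ by the time
$T_n$. Then $\area(E_n)\to0$.
\end{lemma}

\begin{proof}
Take a large constant $L$ and then a small $t_0>0$, both depending only on $f$ and
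$N$. Put $t_k=t_0L^{-3k}$. Fix $K$, and for $1\le k\le K$ define
\[
Y_k=\Bigl\{z:\ t_k/L\le\max_{0\le j\le T_n}H(f_n^j(z))\le Lt_k\Bigr\}.
\]
These are disjoint subsets of $N$. In what follows $n$ is large in terms of $K$.

Let $x\in E_n$. Let $s\le T_n$ be the first time when $H(f_n^s(x))\ge t_k$, and put
$y=f_n^s(x)$. By Lemma~\ref{block}(1), $H(y)\asymp t_k$. Let $m=m(y)$, which is
bounded in terms of $K$, and let $y'=f^m(y)$. The points $f_n^j(y)$, $j\le m$, are
within $o(1)$ of $f^j(y)$. So $H=O(t_k)$ along the $f_n$-orbit of $x$ up to the time
$s+m$.

By Lemma~\ref{robust} and the lifting remark, the inverse branch $g$ of $f_n^{s+m}$
along this orbit is defined and univalent on $B(y',2C)$. All the intermediate
pullbacks of this ball lie within $\varrho_n$-distance $9C$ of the orbit. Recall
that $\varrho_n\to\varrho_X$. So, if $L$ is large, $H\le Lt_k$ on all these
pullbacks, and $H\ge t_k/L$ on the one containing $y$.

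Let $B\subset B(y',C)$ be the disk given by Lemma~\ref{block}(2). For fixed $K$ these
disks belong to a compact family of disks which $f$ maps into $\Da$. Hence
$B\cap f_n^{-1}(G_n)$ has area at least $\frac\delta2\area(B)$. By the assumption on
$G_n$, we have $g(B\cap f_n^{-1}(G_n))\subset Y_k$. By Koebe's theorem, $x$ is
therefore the center of a disk in which $Y_k$ has density at least $c\delta$. Here
$c>0$ depends only on $f$.

Vitali's covering lemma now gives $\area(Y_k)\ge c\delta\area(E_n)/25$. Summing over
$k$, we obtain $\limsup\area(E_n)\le25\area(N)/(c\delta K)$. As $K$ is arbitrary, the
lemma follows.
\end{proof}

We can now prove Theorem~\ref{main}. Passing to an iterate and conjugating by a
translation, it is enough to treat a fixed point at $0$.

Let $\mathcal K_i$ be the compact set of tuples $a=(a_2,\dots,a_d)$ with
$2\le d\le i+1$, $|a_k|\le i$ for all $k$, and $|a_d|\ge1/i$. Write $f[\ta,a]$ for
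$f_{\mu,a}$ with $\mu=e^{2\pi i\ta}$. We construct noble numbers $\al_i$, positive
numbers $\e_i$, and nested closed intervals $I_i$ containing $\al_i$ in their
interiors. Given these, we use the following notation:
\begin{itemize}
\item $\Da_i=\Da(f[\al_i,a])$;
\item $N_i$ is the closed $\e_i$-neighborhood of $\ol{\Da_i}$;
\item $E_i(T)$ is the set of points of $\Da_i$ whose orbit under $f[\ta,a]$ leaves
$N_i$ by the time $T$.
\end{itemize}
The following will hold for all $a\in\mathcal K_i$.

\begin{enumerate}
\item[(A$_i$)] We have $\e_i<\area(\Da_i)$. For $\ta\in I_i$ the set $E_i(i)$ is
empty, and the polynomial hull of $N_i$ contains no periodic point of $f[\ta,a]$ of
period at most $i$, other than $0$.
\item[(B$_i$)] We have $d_H(\ol{\Da_{i+1}},\ol{\Da_i})<\e_i/2$ and $\e_{i+1}<\e_i/2$.
\item[(C$_i$)] Let $\ta\in I_{i+1}$. Suppose that $f[\ta,a]$ has a compact forward
invariant set $P$ which contains all its critical points lying in $N_i$ and
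satisfies $d_H(P,\ol{\Da_{i+1}})\le\e_{i+1}$. Then, for every $T$, the inequality
$\area(E_{i+1}(T))\le\e_{i+1}$ implies that $\area(E_i(T))\le\e_i$.
\end{enumerate}

For any noble $\al_i$, property (A$_i$) can be achieved with arbitrarily small
$\e_i$ and $I_i$. Indeed, $\ol{\Da_i}$ depends continuously on $a\in\mathcal K_i$,
and it is a closed Jordan disk invariant under $f[\al_i,a]$. The only periodic point
of $f[\al_i,a]$ in it is $0$, which is a simple fixed point of every iterate.

Start with any noble $\al_1$, and suppose that $\al_i$, $\e_i$, $I_i$ have been
chosen. For each $n$ consider the candidate $\al_{i+1}=\al_i^{(n)}$ defined by
\eqref{pert}. Choose $\e_{i+1}<1/n$ and $I_{i+1}$ satisfying (A$_{i+1}$). Take
$I_{i+1}$ so small that its points share the first $n+1$ partial quotients of
$\al_{i+1}$. For large $n$ we have $I_{i+1}\subset I_i$. We claim that (B$_i$) and
(C$_i$) also hold for large $n$.

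Otherwise, along a subsequence, there are counterexamples with coefficients
$a^n\to a$ of the same degree, and with data $\ta_n$, $P_n$, $T_n$. Put
$f=f[\al_i,a]$ and $\Da=\Da(f)$. By Theorem~\ref{cont}, the sets $\ol{\Da_i}$ and
$\ol{\Da_{i+1}}$ corresponding to $a^n$ both converge to $\ol\Da$. So (B$_i$) holds,
and the maps $f_n=f[\ta_n,a^n]$ and the sets $P_n$ satisfy $(*)$.

Put $G_n=\Da_{i+1}\setminus E_{i+1}(T_n)$. Since $\area(E_{i+1}(T_n))<1/n$,
Lemma~\ref{fat} shows that the sets $G_n$ have positive lower density in $\Da$. Their
$f_n$-orbits stay in $N_{i+1}$ up to the time $T_n$, and $N_{i+1}\to\ol\Da$. Apply
Lemma~\ref{toll} with $h_1<\e_i/2$. Since $\partial\Da$ has zero area, we get
$\area(E_i(T_n))\to0$. This contradiction proves the claim and completes the
induction.

Let $\ta$ be the common point of the intervals $I_i$. It is irrational, and its
convergents satisfy $\log q_{n+1}\ge q_n$ for infinitely many $n$. So it is not a
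Brjuno number. Let $\Theta$ be the set of all numbers obtained in this way. The
interval $I_1$ can be placed anywhere, and at each step there are infinitely many
admissible choices with disjoint intervals. Hence $\Theta$ is uncountable in every
interval.

Now let $f=f[\ta,a]$, with arbitrary coefficients $a\ne0$. Then $a\in\mathcal K_i$
for all large $i$. By (B$_i$), the sets $\ol{\Da_i}$ converge to a compact set $M$
with $d_H(M,\ol{\Da_i})\le\e_i$. Since $f[\al_i,a]\to f$, we have $f(M)\subset M$.
The sets $N_i$ shrink to $M$, and $f$ has finitely many critical points. So there is
$i_0$ such that, for $i\ge i_0$, every critical point in $N_i$ belongs to $M$. Thus
(C$_i$) applies with $P=M$ for all $i\ge i_0$. Increasing $i_0$, we may assume that
it exceeds the periods of all the finitely many non-repelling cycles of $f$.

Fix $T$. By (A$_i$), the set $E_i(T)$ is empty for all large $i$. Descending
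induction with (C$_i$) gives $\area(E_{i_0}(T))\le\e_{i_0}$. Let $T\to\infty$. We
conclude that the set $\Lambda$ of points whose orbits never leave $N_{i_0}$ has area
at least $\area(\Da_{i_0})-\e_{i_0}>0$.

It remains to see that $\Lambda$ lies in the Julia set. By Sullivan's theorem and the
classification of Fatou components (see \cite{mil}), a bounded orbit in the Fatou set
either converges to an attracting or parabolic cycle or enters a Siegel disk. In the
latter case its limit set contains the center of the disk or a curve surrounding
it. So if $\Lambda$ met the Fatou set, the polynomial hull of $N_{i_0}$ would contain
an attracting, parabolic or Siegel periodic point. By (A$_{i_0}$) this point would be
$0$. But $0$ is a Cremer point by Theorem~\ref{brjuno}. Hence $\Lambda$ is contained
in the Julia set of $f$, and Theorem~\ref{main} is proved. \qed

\end{document}
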